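\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{definition}[thm]{Definition}
\newcommand{\Hh}{\mathcal H}
\newcommand{\Ll}{\mathcal L}
\newcommand{\Ff}{\mathcal F}
\newcommand{\Nn}{\mathcal N}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\capa}{\operatorname{cap}}
\newcommand{\im}{\operatorname{Im}}

\title{Theta functions on parabolic Riemann surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every parabolic Riemann surface $X$ has exactly one theta function. Nothing is assumed about the genus or the period matrix, so Riemann's series diverges in general. The function is defined for almost every characteristic, with respect to a measure on the Jacobian that is given by extremal lengths. It is the limit of the classical theta functions of any closed surfaces approximating $X$, its zeros are the limits of the solutions of their Jacobi inversion problems, and it satisfies Fay's trisecant identity. We also give a necessary and sufficient condition for an arbitrary Riemann surface to have a theta function.
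\end{abstract}

\maketitle

\section{Introduction}

A Riemann surface $X$ is \emph{parabolic}, written $X\in O_G$, if it has no Green's function. Closed surfaces are included. Nevanlinna \cite{Nev} and Ahlfors \cite{Ahl} built the theory of abelian integrals in infinite genus on this class, and a recurring question since then is how much of the theory of closed surfaces survives on it (see \cite{Acc2,AS}). For quadratic differentials and their foliations there is now a good answer. Following Marden and Strebel \cite{MS}, \v Sari\'c \cite{Sar} extended the Hubbard--Masur theorem, the density of Jenkins--Strebel differentials and Kerckhoff's formula to all infinite parabolic surfaces.

Much of the remaining classical theory rests on Riemann's theta function, and in infinite genus this function has been available only on special surfaces. McKean and Trubowitz \cite{MT} constructed it for the spectral curves of Hill's operator, and M\"uller, Schmidt and Schrader \cite{MSS} for further hyperelliptic surfaces. The most general construction known to us is that of Feldman, Kn\"orrer and Trubowitz \cite{FKT}. They sum Riemann's series under a lower bound on the imaginary part of the period matrix $\tau$ which forces $\im\tau_{jj}\to\infty$. This already excludes the periodic ladder, a $\mathbb Z$-cover of a closed surface, where the terms of the series do not tend to zero.

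We construct the theta function on every parabolic surface. What survives in infinite genus is the quotient $\theta(e+u)/\theta(e)$, together with the probability measure $\|\theta(e)\|^2de$. We now make this precise.

Let $\Hh$ be the space of square integrable real harmonic one-forms on $X$. The Hodge star makes it a complex Hilbert space. Integration along a chain $\gamma$ is represented by a vector $\eta_\gamma\in\Hh$ (see \S2). The vectors $\eta_c$, for $c\in H_1(X)=H_1(X,\mathbb Z)$, form the \emph{period lattice}, which need not be discrete. By Accola \cite{Acc1}, $\lambda(c)=\|\eta_c\|^2$ is the extremal length of the homology class $c$. The \emph{Jacobian} $J(X)$ is the compact space of \emph{characteristics}
$$
\chi:H_1(X)\to S^1,\qquad \chi(c+d)=(-1)^{c\cdot d}\chi(c)\chi(d).
$$
The space $\Hh$ acts on $J(X)$ by $(\chi+v)(c)=\chi(c)\exp(2\pi i\int_cv)$.

\begin{definition}\label{def}
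A theta function of $X$ is a Borel probability measure $\mu$ on $J(X)$ together with a holomorphic map $\Theta:\Hh\to L^2(\mu)$, whose values we write as $\chi\mapsto\Theta_\chi(u)$, such that $\Theta(0)=1$ and, for all $u,v\in\Hh$ and $c\in H_1(X)$,
\begin{enumerate}
\item[(i)] $\Theta_\chi(u+\eta_c)=\chi(c)\,e^{\pi\ip u{\eta_c}+\frac\pi2\lambda(c)}\,\Theta_\chi(u)$ for a.e.\ $\chi$;
\item[(ii)] $\mu(B+v)=e^{-\pi\|v\|^2}\int_B|\Theta_\chi(v)|^2d\mu(\chi)$ for every Borel set $B$;
\item[(iii)] $\Theta_\chi(u+v)=e^{\pi\ip uv}\,\Theta_\chi(v)\,\Theta_{\chi+v}(u)$ for a.e.\ $\chi$.
\end{enumerate}
\end{definition}

If $X$ is closed, each $\chi$ has a classical theta function $\theta_\chi$ with the quasi-periodicity (i), unique up to a constant. Give it unit $L^2$-norm as a section over the Jacobian. Then $\Theta_\chi=\theta_\chi/\theta_\chi(0)$ and $d\mu=|\theta_\chi(0)|^2d\chi$ satisfy the definition, where $d\chi$ denotes Haar probability measure. Conditions (ii) and (iii) say that all the $\theta_\chi$ are translates of one function. Our main result is the following (see Theorem \ref{thm:theta} and Corollary \ref{cor:series}).

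\begin{thm}\label{thm:A}
Every parabolic Riemann surface has exactly one theta function. Its measure is determined by $\int\chi(c)\,d\mu=e^{-\frac\pi2\lambda(c)}$. If $H_n$ is generated by the first $n$ pairs of any canonical homology basis, then for each $u\in\Hh$ and a.e.\ $\chi$,
$$
\Theta_\chi(u)=\lim_{n\to\infty}
\frac{\sum_{c\in H_n}\chi(c)\,e^{-\frac\pi2\lambda(c)+\pi\ip u{\eta_c}}}
{\sum_{c\in H_n}\chi(c)\,e^{-\frac\pi2\lambda(c)}}.
$$
\end{thm}

Fix $p\in X$, and let $D_\chi$ be the divisor of zeros of $z\mapsto\Theta_\chi(\eta_{[p,z]})$. On a closed surface, $D_\chi$ is Riemann's solution of the Jacobi inversion problem. These solutions have a limit in infinite genus, and the limit does not depend on how the surface is closed up (see Theorem \ref{thm:limit}).

\begin{thm}\label{thm:B}
Let $\{X_n\}$ be an exhaustion of an open surface $X\in O_G$, and let $Y_n$ be any closed surface containing a conformal copy of $X_n$. Choose $\chi_n\in J(Y_n)$ and $\chi\in J(X)$ at random, using the measures of the theta functions. Then $(\chi_n,D_{\chi_n})$ converges in law to $(\chi,D_\chi)$.
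\end{thm}

The limiting divisor is a function of $\chi$ alone. Thus, although a point of $J(Y_n)$ has arbitrarily many coordinates, the solution of its inversion problem near $p$ is nearly determined, with high probability, by a fixed finite set of them. We also obtain Fay's trisecant identity on every $X\in O_G$ (see Corollary \ref{cor:fay}).

All of the above follows from a uniqueness theorem for entire functions, which we state for arbitrary $X$. A \emph{bordered subsurface} is a relatively compact domain $F\subset X$ bounded by finitely many, and at least one, analytic curves. Let $G$ be its Green's function with pole at $z$, and let $\lambda_F$ be $\lambda$ computed on $F$. In a local parameter, set
$$
\capa_F(z)=\lim_{x\to z}\frac{e^{-G(x)}}{|x-z|},\qquad
\rho(c)=\exp\Big(i\int_c*dG\Big),\qquad
\vartheta(\chi)=\sum_{c\in H_1(F)}\chi(c)e^{-\frac\pi2\lambda_F(c)}.
$$
We will see that $\vartheta$ is a probability density on the torus $J(F)$. Define
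\begin{equation}\label{eq:kappa}
\kappa_F(z)=\capa_F(z)\int_{J(F)}\sqrt{\vartheta(\chi\rho)\,\vartheta(\chi\bar\rho)}\;d\chi\ \le\ \capa_F(z).
\end{equation}
We prove the following (see Theorems \ref{thm:main} and \ref{thm:theta}).

\begin{thm}\label{thm:C}
For any Riemann surface $X$ the following are equivalent.
\begin{enumerate}
\item $X$ has a theta function.
\item No non-zero function in the Fock space of $\Hh$ vanishes on the period lattice.
\item $\inf_F\kappa_F(z)=0$ for every $z\in X$, where $F$ runs over the bordered subsurfaces containing $z$.
\end{enumerate}
\end{thm}

A surface is parabolic exactly when $\inf_F\capa_F(z)=0$, so (3) holds on $O_G$. Condition (2) fails if $X$ has a non-constant analytic function with finite Dirichlet integral, since a linear function then vanishes on the lattice. It can hold outside $O_G$, as we show in \S6 for the Cantor tree surfaces of \cite{Sar}.

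In finite dimensions, (2) is the completeness of the von Neumann lattice of coherent states \cite{BBGK,Per}, and the link between Weyl operators and theta functions goes back to Cartier \cite{Car}. Those arguments use the invariant volume of the underlying vector space, which has no analogue here. Instead, as in \cite{Sar}, we exhaust $X$ and double the subsurfaces. On the double we use an identity of Fay \cite{Fay}, whose relation to kernel functions and capacity is classical (see \cite[Chapter VI]{Fay} and \cite{Hej,Yam}). The new point is that this identity measures the failure of (2), in a way that passes from a subsurface to the whole surface.

Our conclusions hold for almost every characteristic. On the special surfaces of \cite{FKT} the pointwise theory developed there gives finer information. In particular, we do not claim that Abel's sums over $D_\chi$ converge on a general parabolic surface.

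\section{Square integrable differentials and the Fock space}

Let $\Ll$ be the space of square integrable real one-forms on $X$. It is a complex Hilbert space, in which the imaginary unit acts as $*$ and
$$
\ip\alpha\beta=\int_X\alpha\wedge*\beta-i\int_X\alpha\wedge\beta
$$
is linear in $\alpha$. Let $P$ be the orthogonal projection onto the complex subspace $\Hh$. To $v\in\Hh$ we attach the complex-valued form $\hat v=*v-iv$, which is holomorphic. For a chain $\gamma$, and for a point $z$ with a local parameter, define $\eta_\gamma,\xi_z\in\Hh$ by
\begin{equation}\label{eq:eta}
\ip{\eta_\gamma}v=\int_\gamma\hat v,\qquad \ip{\xi_z}v=\frac{\hat v}{dz}(z)\qquad(v\in\Hh).
\end{equation}
The vectors $\xi_z$ span a dense subspace. The \emph{Abel map} $z\mapsto\eta_{[p,z]}$ is holomorphic on the universal cover $\tilde X$. A superscript, as in $\eta_\gamma^F$, indicates that an object is formed on another surface.

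A cycle $c$ has a smooth closed dual form $\alpha_c$ with compact support, so that $\int_X\alpha_c\wedge\omega=\int_c\omega$ for closed $\omega$. Then $\eta_c=P\alpha_c$, and $\alpha_c-\eta_c$ lies in the closure of $dC_0^\infty(X)$. Hence
\begin{equation}\label{eq:int}
\im\ip v{\eta_c}=\int_cv,\qquad \im\ip{\eta_d}{\eta_c}=c\cdot d.
\end{equation}

The \emph{Fock space} $\Ff=\Ff(\Hh)$ is the Hilbert space of entire functions on $\Hh$ with reproducing kernels $e_v(u)=e^{\pi\ip uv}$. Thus $\ip\Phi{e_v}=\Phi(v)$, and the $e_v$ span a dense subspace. The linear function $\ell_v(u)=\pi\ip uv$ satisfies
$$
\ip\Phi{\ell_v}=d\Phi(0)v,\qquad \|\ell_v^n\|^2=n!\,(\pi\|v\|^2)^n.
$$
The Weyl operators
$$
(W_v\Phi)(u)=e^{\pi\ip uv-\frac\pi2\|v\|^2}\Phi(u-v)
$$
are unitary and strongly continuous in $v$, and $W_vW_w=e^{-\pi i\im\ip vw}W_{v+w}$. The Fock space of an orthogonal sum is the tensor product of the Fock spaces of the summands, and the Weyl operators factor accordingly.

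Write $W_c=W_{\eta_c}$. By (\ref{eq:int}) these operators commute and $W_cW_d=(-1)^{c\cdot d}W_{c+d}$. The spectral theorem gives a functional calculus $f\mapsto M_f$ for bounded Borel functions on $J(X)$, in which the function $\overline{\chi(c)}$ corresponds to $W_c$. By (\ref{eq:int}) again,
\begin{equation}\label{eq:cov}
W_vM_fW_v^{-1}=M_{f(\,\cdot\,+v)}.
\end{equation}
Each $\Phi\in\Ff$ has a spectral measure $\mu_\Phi(B)=\|M_{1_B}\Phi\|^2$. From now on $\mu$ is the spectral measure of the constant function $1$, so that $\int\chi(c)\,d\mu=e^{-\frac\pi2\lambda(c)}$.

The map $Uf=M_f1$ extends to an isometry of $L^2(\mu)$ onto the closed span $\Ff_0$ of the functions $e_{\eta_c}$. The orthogonal complement $\Nn$ of $\Ff_0$ consists of the functions that vanish on the period lattice. Both subspaces are invariant under all $M_f$.

\begin{lem}\label{lem:ac}
Every $\mu_\Phi$ is absolutely continuous with respect to $\mu$.
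\end{lem}

\begin{proof}
Suppose that $\mu(B)=0$ and that $Q=M_{1_B}$ fixes a unit vector $\Phi$. The projections $Q_v=W_vQW_v^{-1}$ commute by (\ref{eq:cov}), and $Q_v\Phi\to\Phi$ as $v\to0$. Since $Q1=0$, we have $Q_ve_v=0$.

Let $w_1,w_2,\dots$ run through a countable dense subset of $\Hh$, taking each value infinitely often. Choose $t_j\searrow0$ so that $v_j=t_jw_j$ satisfies $\|\Phi-Q_{v_j}\Phi\|\le2^{-j-1}$. The limit $\Psi=\lim_nQ_{v_1}\cdots Q_{v_n}\Phi$ is within $1/2$ of $\Phi$ and is fixed by every $Q_{v_j}$. Therefore $\Psi(v_j)=\ip\Psi{Q_{v_j}e_{v_j}}=0$ for all $j$. The zeros of $\Psi$ on each line $\mathbb Cw_j$ accumulate at the origin, so $\Psi$ vanishes on all these lines. Hence $\Psi=0$, a contradiction.
\end{proof}

\begin{lem}\label{lem:gram}
Let $\{X_n\}$ be an exhaustion of an open surface $X$ by bordered subsurfaces.
\begin{enumerate}
\item The inner products among the vectors $\eta_\gamma,\xi_z$ formed on $X_n$ converge to those formed on $X$.
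\item If $X\in O_G$, the same is true with $X_n$ replaced by any closed surfaces $Y_n\supset X_n$.
\end{enumerate}
\end{lem}

\begin{proof}
By polarization it is enough to consider the norm of a finite linear combination of these vectors. On a surface $Z$ this norm is $\|L\|_Z=\sup\{|L(v)|:v\in\Hh^Z,\ \|v\|\le1\}$, where $L$ is the corresponding combination of the right sides of (\ref{eq:eta}). Restriction of forms shows that $\|L\|_Z$ decreases as $Z$ grows. Extremal forms on $X_n$ subconverge locally uniformly to a harmonic form of norm at most one on $X$. This proves (1), and also the upper bound in (2).

Let $X\in O_G$. A harmonic function on $X$ with finite Dirichlet integral is constant \cite{AS}, so the real span of the $\eta_c$ is dense in $\Hh$. Given a unit vector $v\in\Hh$ and $\epsilon>0$, there are therefore smooth closed forms $\alpha,\beta$ with compact support such that $\|\alpha-v\|<\epsilon$ and $\|\beta-*v\|<\epsilon$. Then $\|\alpha+*\beta\|<2\epsilon$. For large $n$ let $v_n$ be the harmonic part of $\alpha$ on $Y_n$. The exact form $\alpha-v_n$ is orthogonal to $v_n$ and to $*\beta$ in the real inner product, so
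$$
\|\alpha-v_n\|^2=\operatorname{Re}\ip{\alpha-v_n}{\alpha+*\beta}\le2\epsilon\|\alpha-v_n\|.
$$
Thus $\|v_n\|\le1+\epsilon$, and $v_n$ is within $3\epsilon$ of $v$ in $L^2(X_n)$. It follows that $|L(v_n)-L(v)|\le3\epsilon\|L\|_{X_n}$, which gives the lower bound.
\end{proof}

\section{Entire functions that vanish on the period lattice}

\begin{thm}\label{thm:main}
For any Riemann surface $X$, we have $\Nn=0$ if and only if $\inf_F\kappa_F(z)=0$ for all $z\in X$. In particular, $\Nn=0$ when $X\in O_G$.
\end{thm}

In \S3.1 we compute the component of a linear function in $\Nn$ for a bordered surface. In \S3.2 this gives a Schwarz lemma on $X$, and in \S3.3 we pass from linear functions to all of $\Ff$.

\subsection{The theta function of the double surface}
In this subsection all objects are formed on a bordered subsurface $F$. Fix $z\in F$, and put $\xi=\xi_z$, $\ell=\ell_\xi$, $q_c=e^{-\frac\pi2\lambda(c)}$ and $s_c=\pi\ip\xi{\eta_c}$. Directly from the definitions,
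\begin{equation}\label{eq:coef}
\ip{W_c1}1=q_c,\qquad \ip{W_c1}\ell=s_cq_c,\qquad \ip{W_c\ell}\ell=(\pi\|\xi\|^2-|s_c|^2)q_c.
\end{equation}
The quadratic form $\lambda$ is positive definite on $H_1(F,\mathbb R)$, as (\ref{eq:tau}) below shows. Hence the measures $f\mapsto\ip{M_f1}1$, $\ip{M_f1}\ell$ and $\ip{M_f\ell}\ell$ have the real analytic densities
$$
\vartheta=\sum_c\chi(c)q_c,\qquad
\vartheta_1=\sum_c\chi(c)s_cq_c,\qquad
\vartheta_2=\sum_c\chi(c)(\pi\|\xi\|^2-|s_c|^2)q_c
$$
with respect to $d\chi$. In particular $\vartheta$ is a probability density, and $\vartheta>0$ a.e.

\begin{lem}\label{lem:double}
$\vartheta(\chi)\vartheta_2(\chi)-|\vartheta_1(\chi)|^2=\capa_F(z)^2\,\vartheta(\chi\rho)\,\vartheta(\chi\bar\rho)$.
\end{lem}

\begin{proof}
We recall what we need from \cite[Chapters I, II]{Fay}. Take a closed surface with a canonical basis $A_j,B_j$, holomorphic differentials with $\int_{A_k}\omega_j=\delta_{jk}$, period matrix $\tau$ and theta function $\theta(e)=\sum_{m}\exp(\pi i\,m^t\tau m+2\pi i\,m^te)$. Let $E$ be its prime form. Then $\beta(x,y)=\partial_x\partial_y\log E(x,y)$ is the unique symmetric bidifferential with singularity $(x-y)^{-2}$ and zero $A$-periods. The form $d_x\log(E(x,b)/E(x,a))$ is the differential of the third kind with residues $1,-1$ at $b,a$ and zero $A$-periods. Its $B_j$-period is $2\pi i\int_a^b\omega_j$, for a path from $a$ to $b$ that avoids the basis. Finally, \cite[Corollary 2.12]{Fay} states that, with $\delta=(\int_x^y\omega_j)_j$,
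\begin{equation}\label{eq:fay}
\frac{\theta(e+\delta)\theta(e-\delta)}{\theta(e)^2E(x,y)^2}
=\beta(x,y)+\sum_{j,l}\frac{\partial^2\log\theta}{\partial e_j\partial e_l}(e)\,\omega_j(x)\omega_l(y).
\end{equation}

We apply this on the double $\widehat F$, whose reflection we denote by $\iota$. Join $z$ to $\partial F$ by a simple arc, and let $V$ be a thin $\iota$-invariant disk around the double of the arc. Use a coordinate on $V$ in which $\iota$ is complex conjugation. Both sides of the lemma scale in the same way under a change of parameter at $z$.

\smallskip\noindent\emph{The period matrix.}
Let $c_1,\dots,c_g$ be a basis of $H_1(F)$. By Lefschetz duality there are relative cycles $a_k$ in $(F,\partial F)$ with $\int_{a_k}\alpha_{c_j}=\delta_{jk}$. We take all these chains disjoint from $V$. Put
$$
A_k=a_k-\iota a_k,\qquad B_j=c_j-\sum_{l>j}(c_j\cdot c_l)A_l.
$$
Since $\iota$ reverses orientation and $\iota A_k=-A_k$, we have $A_k\cdot A_l=0$. Also $A_k\cdot c_j=\delta_{jk}$. Hence $A_j,B_j$ is a canonical basis of $\widehat F$.

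The form $\eta_j=\eta_{c_j}$ differs from $\alpha_{c_j}$ by the differential of a function that vanishes on $\partial F$. It therefore extends to a harmonic form on $\widehat F$ with $\iota^*\eta_j=-\eta_j$ and $\iota^*(*\eta_j)=*\eta_j$. The normalized differentials are $\omega_j=\frac12(\eta_j+i*\eta_j)$, and $\omega_j(\bar x)=-\overline{\omega_j(x)}$ on $V$. Integrating over $B_j$ gives
\begin{equation}\label{eq:tau}
\tau_{jl}=-\tfrac12\,c_j\cdot c_l+\tfrac i2\operatorname{Re}\ip{\eta_j}{\eta_l}\qquad(j\le l).
\end{equation}
As $e$ runs through $\mathbb R^g/\mathbb Z^g$, the characteristic
$$
\chi_e\Big(\sum m_jc_j\Big)=(-1)^{\sum_{j<l}m_jm_l\,c_j\cdot c_l}\,e^{2\pi i\,m^te}
$$
runs through $J(F)$, and (\ref{eq:tau}) says that $\theta(e)=\vartheta(\chi_e)$. By (\ref{eq:eta}), $s_{c_j}=-2\pi i\,\omega_j(z)$. With $D=\sum\omega_j(z)\,\partial/\partial e_j$ and $\bar D=\sum\overline{\omega_j(z)}\,\partial/\partial e_j$ we obtain
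\begin{equation}\label{eq:D}
\vartheta_1(\chi_e)=-D\theta(e),\qquad \vartheta_2(\chi_e)=\pi\|\xi\|^2\theta(e)+D\bar D\theta(e).
\end{equation}

\smallskip\noindent\emph{The Green's function.}
On $V\times V$, the function $E(x,y)/(y-x)$ is symmetric, has no zeros and equals one on the diagonal. These properties and $\beta$ determine it. Since $\iota A_k=-A_k$, we have $\overline{\beta(\bar x,\bar y)}=\beta(x,y)$, and so $\overline{E(\bar x,\bar y)}=E(x,y)$. In particular $E(z,\bar z)$ is purely imaginary.

For $y\in V\cap F$, extend the Green's function $G(\cdot,y)$ to an odd function on $\widehat F$. The form $2\partial_xG=dG+i*dG$ has residues $1,-1$ at $\bar y,y$. Its $A$-periods vanish, since $*dG$ is $\iota$-invariant. It therefore equals $d_x\log(E(x,\bar y)/E(x,y))$, and
$$
G(x,y)=\log\left|\frac{E(x,\bar y)}{E(x,y)}\right|
$$
because both sides vanish for real $x$. This has three consequences. First,
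$$
E(z,\bar z)^2=-\capa_F(z)^{-2}.
$$
Second, the $B$-periods show that $\delta_j=\int_z^{\bar z}\omega_j=\frac1{2\pi}\int_{c_j}*dG(\cdot,z)$, so that $\chi_{e\pm\delta}=\chi_e\rho^{\pm1}$. Third, $\|\xi\|^2$ is the Bergman kernel of $F$ at $(z,z)$, and this kernel equals $-\frac2\pi\partial_x\partial_{\bar y}G(x,y)$ by Schiffer's formula \cite{SS}. Hence $\beta(z,\bar z)=-\pi\|\xi\|^2$.

Now take $x=z$, $y=\bar z$ and $e$ real in (\ref{eq:fay}), and multiply by $-\theta(e)^2$. Since $\theta$ is real on $\mathbb R^g$, the result is
$$
\capa_F(z)^2\,\theta(e+\delta)\theta(e-\delta)=\pi\|\xi\|^2\theta^2+\theta\,D\bar D\theta-|D\theta|^2.
$$
By (\ref{eq:D}) this is the lemma.
\end{proof}

Write $\ell=Uh+\ell^\perp$ with $\ell^\perp\in\Nn$. Then $\bar h\vartheta=\vartheta_1$ and $\mu_\ell=|h|^2\mu+\mu_{\ell^\perp}$. Thus $\mu_{\ell^\perp}$ has density $\vartheta_2-|\vartheta_1|^2/\vartheta$, and Lemma \ref{lem:double} gives
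\begin{equation}\label{eq:key}
\kappa_F(z)=\int_{J(F)}\Big(\frac{d\mu}{d\chi}\cdot\frac{d\mu_{\ell^\perp}}{d\chi}\Big)^{1/2}d\chi.
\end{equation}

\subsection{A Schwarz lemma on the whole surface}

\begin{lem}\label{lem:schwarz}
Let $F$ be a bordered subsurface of $X$ and $z\in F$. If $\Phi\in\Nn$ and $\mu_\Phi\le\mu$, then
$$
|d\Phi(0)\xi_z|\le\kappa_F(z).
$$
\end{lem}

\begin{proof}
Extend forms by zero to regard $\Hh^F$ as a closed complex subspace of $\Ll$. By (\ref{eq:eta}), $P\eta_c^F=\eta_c$ for $c\in H_1(F)$, and $P\xi_z^F=\xi_z$. Let $\Phi^F\in\Ff(\Hh^F)$ be the restriction of $\Phi\circ P\in\Ff(\Ll)$. It vanishes on the period lattice of $F$, and $d\Phi^F(0)\xi^F_z=d\Phi(0)\xi_z$. We claim that its spectral measure is at most $\mu^F$.

The operators $W_{\eta^F_c}$ act on $\Ff(\Ll)$, and they assign to each element of that space a spectral measure on $J(F)$. Put $\epsilon_c=\eta_c^F-\eta_c\in\Hh^\perp$. In $\Ff(\Ll)=\Ff(\Hh)\otimes\Ff(\Hh^\perp)$ we have $\Psi\circ P=\Psi\otimes1$, so for every $\Psi\in\Ff$,
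\begin{equation}\label{eq:conv}
\ip{W_{\eta_c^F}(\Psi\circ P)}{\Psi\circ P}=\ip{W_c\Psi}\Psi\;e^{-\frac\pi2\|\epsilon_c\|^2}.
\end{equation}
The last factor is a Gaussian function of $c$. It is therefore the Fourier transform of a probability measure $\nu$ on the character group of $H_1(F)$. Let $r:J(X)\to J(F)$ be the restriction map. By (\ref{eq:conv}), the spectral measure of $\Psi\circ P$ is the convolution $(r_*\mu_\Psi)*\nu$. Taking $\Psi=\Phi$ and $\Psi=1$, we get
$$
(r_*\mu_\Phi)*\nu\le(r_*\mu)*\nu=\mu^F.
$$
Restriction of functions to $\Hh^F$ is an orthogonal projection that commutes with the $W_{\eta_c^F}$, so it does not increase spectral measures. This proves the claim.

Since $\Phi^F\in\Nn^F$, we have $d\Phi^F(0)\xi_z^F=\ip{\Phi^F}{\ell^\perp}$ in the notation of \S3.1. By the Cauchy--Schwarz inequality for spectral measures, the modulus of this number is at most the integral of the geometric mean of the densities of $\mu_{\Phi^F}$ and $\mu_{\ell^\perp}$. The lemma follows from the claim and (\ref{eq:key}).
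\end{proof}

\subsection{From linear functions to the whole Fock space}

\begin{lem}\label{lem:linear}
If $\ell_v\in\Ff_0$ for every $v\in\Hh$, then $\Ff_0=\Ff$.
\end{lem}

\begin{proof}
Decompose $\Ff$ into cyclic subspaces for the operators $M_f$. By Lemma \ref{lem:ac}, this gives an isometric embedding of $\Ff$ into $L^2(\mu;l^2)$ under which $M_f$ is multiplication by $f$.

Fix $v$, and for real $t$ put $\psi(t)=e_{tv}=\sum t^n\ell_v^n/n!$. The sum $\sum R^n\|\ell_v^n\|/n!$ is finite for every $R$. Hence, for a.e.\ $\chi$, the fibre $\psi_\chi(t)\in l^2$ is given by an everywhere convergent power series in $t$. Moreover $\psi_\chi(0)$ is a unit vector, because $\psi(0)=1$ has spectral measure $\mu$.

The derivative $\psi'(t)=\ell_ve_{tv}$ is a linear combination of $W_{tv}\ell_v$ and $W_{tv}1$, so it lies in $W_{tv}\Ff_0$. By (\ref{eq:cov}) this subspace is the closure of the set of vectors $M_f\psi(t)$. Thus for a.e.\ $\chi$ we have $\psi'_\chi(t)\in\mathbb C\psi_\chi(t)$ at all rational $t$. It follows that the line $\mathbb C\psi_\chi(t)$ is constant for $t$ near $0$. By analyticity, $\psi_\chi(1)=h(\chi)\psi_\chi(0)$ for some $h\in L^2(\mu)$. Hence $e_v=Uh\in\Ff_0$ for every $v$.
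\end{proof}

\noindent\emph{End of the proof of Theorem \ref{thm:main}.}
Assume that $\inf_F\kappa_F(z)=0$ for all $z$, and let $\Phi\in\Nn$. Let $B_n$ be the set where $d\mu_\Phi/d\mu\le n^2$. Lemma \ref{lem:schwarz} applies to $M_{1_{B_n}}\Phi/n$ and shows that its differential at $0$ vanishes on every $\xi_z$, and so on $\Hh$. By Lemma \ref{lem:ac}, $M_{1_{B_n}}\Phi\to\Phi$. Hence $\Phi$ is orthogonal to every $\ell_v$. Thus $\ell_v\in\Ff_0$, and $\Nn=0$ by Lemma \ref{lem:linear}.

Conversely, assume $\Nn=0$. By (\ref{eq:kappa}) we may assume that $X$ is open. Given $z$ and $\epsilon>0$, choose a finite sum with $\|\ell_{\xi_z}-\sum a_cW_c1\|<\epsilon$. This norm is a continuous function of the inner products among $\xi_z$ and the $\eta_c$. By Lemma \ref{lem:gram}(1), the same inequality holds on a large bordered subsurface $F$. There $\|\ell^\perp\|<\epsilon$, and (\ref{eq:key}) gives $\kappa_F(z)\le\|\ell^\perp\|<\epsilon$. \qed

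\section{The theta function of a parabolic surface}

\begin{thm}\label{thm:theta}
A Riemann surface has a theta function if and only if $\Nn=0$. The theta function is then unique, its measure is $\mu$, and
\begin{equation}\label{eq:orth}
\int\Theta_\chi(u)\overline{\Theta_\chi(v)}\,d\mu(\chi)=e^{\pi\ip uv}.
\end{equation}
\end{thm}

\begin{proof}
Let $(\nu,\Theta)$ be a theta function. Condition (ii) with $B=J(X)$ gives (\ref{eq:orth}) for the measure $\nu$ when $u=v$. Both sides are holomorphic in $u$ and antiholomorphic in $v$, so they agree everywhere. By (i), $\Theta_\chi(\eta_c)=\chi(c)e^{\frac\pi2\lambda(c)}$. Therefore
\begin{equation}\label{eq:fourier}
\int\Theta_\chi(u)\overline{\chi(c)}\,d\nu(\chi)=e^{-\frac\pi2\lambda(c)+\pi\ip u{\eta_c}}.
\end{equation}
The functions $\chi(c)$ span a dense subspace of $C(J(X))$. Taking $u=0$ shows that $\nu=\mu$, and then (\ref{eq:fourier}) determines $\Theta$. By (\ref{eq:orth}), $e_u\mapsto\overline{\Theta(u)}$ extends to a linear isometry $\Ff\to L^2(\mu)$. It maps $\Ff_0$ onto $L^2(\mu)$, so $\Nn=0$.

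Conversely, let $\Nn=0$, so that $U$ is unitary. Define $\Theta(u)=\overline{U^{-1}e_u}$. This map is holomorphic and $\Theta(0)=1$. Put
$$
k_v=U^{-1}W_v1=e^{-\frac\pi2\|v\|^2}\,\overline{\Theta(v)}.
$$
For bounded $f$, (\ref{eq:cov}) gives
\begin{equation}\label{eq:shift}
U^{-1}W_vUf=f(\,\cdot+v)\,k_v.
\end{equation}
Taking $f=1_{B+v}$ and comparing norms gives (ii). In particular translations preserve null sets, so (\ref{eq:shift}) extends to all $f\in L^2(\mu)$. With $f=k_u$ it reads
$$
e^{-\pi i\im\ip vu}\,k_{u+v}(\chi)=k_u(\chi+v)\,k_v(\chi),
$$
which is the complex conjugate of (iii). Finally $\chi+\eta_c=\chi$ and $k_{\eta_c}=\overline{\chi(c)}$, so (i) is the case $v=\eta_c$ of (iii).
\end{proof}

Theorems \ref{thm:main} and \ref{thm:theta} prove Theorem \ref{thm:C}. A \emph{canonical homology basis} of $X$ is a sequence of pairs of cycles with the standard intersection numbers which generates $H_1(X)$ modulo the dividing cycles, that is, modulo the radical of the intersection form \cite{AS}.

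\begin{cor}\label{cor:series}
Every $X\in O_G$ has a unique theta function. The quotients in Theorem \ref{thm:A} converge to $\Theta(u)$ almost everywhere and in $L^2(\mu)$.
\end{cor}

\begin{proof}
Only the convergence remains to be proved. If $c$ is dividing, then $\eta_c$ has no periods by (\ref{eq:int}). Since $X\in O_G$, we get $\eta_c=0$, and so $\chi(c)=1$ a.e. Hence the restrictions $\chi|_{H_n}$ generate the Borel sets modulo null sets.

By (\ref{eq:int}), $\lambda$ is positive definite on $H_n\otimes\mathbb R$, so both series converge absolutely. By (\ref{eq:fourier}), they are the densities of the images of $\Theta(u)\mu$ and $\mu$ under $\chi\mapsto\chi|_{H_n}$. Their quotient is the conditional expectation of $\Theta(u)$ given $\chi|_{H_n}$, and the martingale convergence theorem applies.
\end{proof}

\section{Approximations by closed surfaces, Jacobi inversion and Fay's identity}

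In this section $X\in O_G$ is open. Fix $p\in\tilde X$. The map $z\mapsto\Theta(\eta_{[p,z]})$ from $\tilde X$ to $L^2(\mu)$ is holomorphic. Its power series on the disk or plane $\tilde X$ converges locally uniformly for a.e.\ $\chi$, and defines a holomorphic function
$$
f_\chi(z)=\Theta_\chi(\eta_{[p,z]}),\qquad f_\chi(p)=1.
$$
By (i), a covering transformation multiplies $f_\chi$ by a function without zeros. The zeros of $f_\chi$ thus define a divisor $D_\chi$ on $X$. We regard divisors as locally finite measures, with the weak* topology.

Let $\{X_n\}$ be an exhaustion by bordered subsurfaces, and let $Y_n\supset X_n$ be closed surfaces with theta functions $(\mu_n,\Theta^n)$. Let $\chi_n$ have law $\mu_n$, and put $f_n(z)=\Theta^n_{\chi_n}(\eta^{Y_n}_{[p,z]})$. This is defined on any given compact subset of $\tilde X$ for large $n$. By Riemann's theorem, its zeros are those of the solution $D_{\chi_n}$ of the Jacobi inversion problem on $Y_n$. The next theorem contains Theorem \ref{thm:B}.

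\begin{thm}\label{thm:limit}
For every chain $\gamma$ in $X$ and $\epsilon>0$ there is a finite sum $Q(\chi)=\sum a_c\chi(c)$, independent of the surfaces $Y_n$, such that
$$
\int|\Theta^n_\chi(\eta_\gamma^{Y_n})-Q(\chi)|^2d\mu_n(\chi)<\epsilon
$$
for all large $n$. Moreover $(\chi_n,f_n,D_{\chi_n})$ converges in law to $(\chi,f_\chi,D_\chi)$, where $\chi$ has law $\mu$, for pointwise convergence of characteristics and locally uniform convergence of functions.
\end{thm}

\begin{proof}
Choose $Q$ with $\int|\Theta_\chi(\eta_\gamma)-Q|^2d\mu<\epsilon$. Recall that $\chi(c)=e^{-\frac\pi2\lambda(c)}\Theta_\chi(\eta_c)$. By (\ref{eq:orth}), the integral is a continuous function of the inner products among $\eta_\gamma$ and the $\eta_c$. The integral on $Y_n$ is the same function of the inner products on $Y_n$. The first statement now follows from Lemma \ref{lem:gram}(2).

The same lemma gives $\int\chi(c)\,d\mu_n\to\int\chi(c)\,d\mu$ for every $c$. A product of the functions $\chi(c)$ and their conjugates is again such a function up to sign, so any finitely many $\chi_n(c)$ converge jointly in law. By the first statement, this remains true if we adjoin finitely many values of $f_n$.

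For $z$ in a compact set and $n\ge m$ with $m$ large, the expectation of $|f_n(z)|^2$ is
$$
\exp\big(\pi\|\eta^{Y_n}_{[p,z]}\|^2\big)\le\exp\big(\pi\|\eta^{X_m}_{[p,z]}\|^2\big).
$$
By the mean value inequality and Montel's theorem, the laws of the $f_n$ are tight. Hence $(\chi_n,f_n)$ converges in law to $(\chi,f_\chi)$. Since $f_\chi(p)=1$, Hurwitz's theorem gives the joint convergence of the divisors.
\end{proof}

Fay's identity says that the Kummer variety of a Jacobian has a four-parameter family of trisecants. It holds in this form on $X$.

\begin{cor}\label{cor:fay}
Let $z_1,\dots,z_4\in\tilde X$ lie over distinct points, and put $u_{jk}=\eta_{[z_k,z_j]}$. There are constants $C_0,C_1,C_2$, not all zero and independent of $\chi$, such that for a.e.\ $\chi$
$$
C_0\,\Theta_\chi(u_{13}+u_{24})+C_1\,\Theta_\chi(u_{13})\Theta_\chi(u_{24})+C_2\,\Theta_\chi(u_{14})\Theta_\chi(u_{23})=0.
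$$
\end{cor}

\begin{proof}
On $Y_n$, the trisecant identity \cite[Chapter II]{Fay} is a non-trivial linear relation, with coefficients independent of $e$, among
$$
\theta(e)\theta(e+u_{13}+u_{24}),\qquad\theta(e+u_{13})\theta(e+u_{24}),\qquad\theta(e+u_{14})\theta(e+u_{23}).
$$
We have $\Theta^n_\chi(u)=\exp(q(u)+L(u))\,\theta(e+u)/\theta(e)$, where the quadratic form $q$ is fixed, while $e$ and the linear form $L$ depend on $\chi$. The factors involving $L$ cancel, because $u_{13}+u_{24}=u_{14}+u_{23}$. Thus the corollary holds on $Y_n$, with a coefficient vector that we take of unit length. Pass to a subsequence along which these vectors converge. The proof of Theorem \ref{thm:limit} shows that the five values of $\Theta^n$ in the relation converge jointly in law, so the relation holds in the limit.
\end{proof}

\section{The Cantor tree surface}

We finish by showing that the integral in (\ref{eq:kappa}) matters, so that the converse of Theorem \ref{thm:A} is false. Let $X$ be the planar Cantor tree surface of \cite[\S8]{Sar}. It is exhausted by unions $X_n$ of geodesic pairs of pants, where $X_n$ has $2^{n+1}$ boundary geodesics, each of length $l_n=(n+1)^r/2^{n+1}$. For $r>2$ we have $X\notin O_G$ by \cite[Theorem 8.3]{Sar}.

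\begin{prop}
For $r>2$ the non-parabolic surface $X$ has a theta function.
\end{prop}

\begin{proof}
Fix $z\in X$ and let $F$ be the interior of $X_n$, with boundary curves $b_j$. By the collar lemma, $b_j$ has a dual form $\alpha_j$ supported in its half-collar in $F$ with $\|\alpha_j\|^2\le Cl_n$. Hence $\lambda_F(b_j)\le Cl_n$.

Since $F$ is planar, its characteristics are characters. Thus $\mu^F$ is the law of $e^{it}$, where $t:H_1(F)\to\mathbb R$ is a centered Gaussian homomorphism and $t(c)$ has variance $\pi\lambda_F(c)$. We have $\sum_jt(b_j)=0$. The probability that some $|t(b_j)|$ exceeds $1$ is at most $2^{n+2}\exp(-1/(2\pi Cl_n))$, which tends to zero.

The fluxes $\phi_j=\int_{b_j}*dG=\int_F\alpha_j\wedge*dG$ add up to $-2\pi$. Since $X\notin O_G$, there is a constant $M$, independent of $n$, with $G<M$ outside a fixed neighborhood of $z$. The Dirichlet integral of $G$ over $\{G<M\}$ is $2\pi M$. Hence $|\phi_j|^2\le2\pi MCl_n<1$ for large $n$.

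It follows that, with probability tending to one, the sum of the principal arguments of the numbers $\chi(b_j)$ equals $-2\pi$ for $\chi=e^{it}\rho$ and $2\pi$ for $\chi=e^{it}\bar\rho$. So the two probability densities in (\ref{eq:kappa}) concentrate on disjoint sets, and the integral there tends to zero. The capacities $\capa_F(z)$ decrease with $n$. Therefore $\kappa_F(z)\to0$, and Theorem \ref{thm:C} applies.
\end{proof}

\end{document}
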